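# On the Class Group of a Noetherian Local Domain

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper determines the abelian groups that occur as class groups of Noetherian local domains. A group $G$ occurs if and only if there is a prime $p$ such that the $\ell$-ranks of $G$, for $\ell\neq p$, have a finite upper bound. In particular, Claborn's realization theorem fails for Noetherian local rings, although all torsion-free groups and all $p$-groups occur. We give the exact list in equal characteristic zero, in prime characteristic, and in mixed characteristic, and also for domains with a given finite number of maximal ideals. The restrictions hold without normality or excellence, and each group on the list is realized by a normal domain of any prescribed dimension $d\ge 2$. As an application, we determine the class groups of Noetherian $\mathbb Z_+$-graded domains with local degree zero part.

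## 0. Introduction

Rings in this paper are commutative with identity. The words "local" and "semilocal" include the Noetherian hypothesis, while "quasi-local" does not. The letters $p$ and $\ell$ denote prime numbers. The *$\ell$-rank* of an abelian group $G$ is
$$r_\ell(G)=\dim_{\mathbb F_\ell}\{g\in G\mid \ell g=0\}.$$
We write $G^{(\kappa)}$ for the direct sum of $\kappa$ copies of $G$.

For a domain $R$, let $Cl(R)$ be the class group in the sense of Bouvier [4], that is, the $t$-invertible fractional $t$-ideals modulo the principal ones. When $R$ is Noetherian and normal, this is the divisor class group. When $R$ is graded, the classes of homogeneous ideals form a subgroup $HCl(R)$. Our general references are [9], [15], and [23].

Claborn [7] proved that every abelian group is the class group of a Dedekind domain. Chouinard [6] realized every abelian group by a Krull semigroup ring, and deduced that every abelian group is the class group of a quasi-local Krull domain. Thus neither the ascending chain condition alone, nor the uniqueness of the maximal ideal alone, restricts the class group. This leads to our first question: *Which abelian groups are class groups of Noetherian local domains?* Brevik and Nollet [5] raised it for local rings of normal complex varieties, and realized all finitely generated groups. We know of no earlier answer in general.

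The graded theory runs in parallel. D.F. Anderson [1] proved that $Cl(R)=HCl(R)$ for graded Krull domains. El Baghdadi, Izelgue, and Kabbaj [8] showed that a $\mathbb Z_+$-graded domain satisfies this equality exactly when it is almost normal, and they extended Chouinard's computation to integrally closed semigroup rings. This suggests a second question: *Which abelian groups are class groups of Noetherian $\mathbb Z_+$-graded domains with $R_0$ local, whether almost normal or not?*

The two questions have the same answer. By Theorems 2.8 and 3.1, the groups $G$ that occur are exactly the following.

- In equal characteristic zero: those with $\sup_\ell r_\ell(G)<\infty$.
- In characteristic $p$: those with $\sup_\ell r_\ell(p^eG)<\infty$ for some $e\ge0$.
- In mixed characteristic $(0,p)$: those with $\sup_{\ell\ne p}r_\ell(G)<\infty$.

Section 1 proves that these conditions are necessary for local domains. The difficulty is that the completion of a local domain, even a normal one, need not be reduced, equidimensional, or $(S_2)$. Section 2 proves that they are sufficient. It also shows, in Theorem 2.9, that $G$ is the class group of a Noetherian domain with $n$ maximal ideals if and only if its ranks are bounded outside a set of at most $n$ primes. Section 3 treats graded domains.

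Section 1 builds on several earlier finiteness results. The study of two-dimensional normal singularities through a resolution goes back to Mumford [24] and Lipman [21]; see also Grothendieck and Murre [13]. Boutot [3] constructed the local Picard scheme. Kollár [20] studied its behavior under normalization and under restriction to a divisor, for $(S_2)$ schemes essentially of finite type over a field. We use the same two reductions. For the restriction of torsion classes of invertible order, see [12] and [10], and for torsion in Picard groups of algebraic schemes, see [14]. The finiteness of $r_\ell(Cl(R))$ for a single invertible $\ell$ can also be deduced from Gabber's finiteness theorem [19, Exp. XIII], together with Lemmas 1.3 and 1.4 below. The classification requires a bound independent of $\ell$, as well as control of the $p$-primary part.

Section 2 follows the method by which Heitmann [17, 18] constructed factorial rings with a given completion. The new ingredient is a family of pairwise coprime divisors that is carried through the construction and fixes the class group.

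## 1. Torsion in the class group of a local domain

We begin with some terminology. Let $A$ be a nonzero ring and $b\ge0$ an integer. An abelian group $G$ is *$b$-bounded over $A$* if

- $r_\ell(G)\le b$ for every prime $\ell$ invertible in $A$, and
- $r_p(p^bG)\le b$ if $A$ has prime characteristic $p$.

It is *bounded over $A$* if it is $b$-bounded for some $b$. A group that is $b$-bounded over a nonzero $A$-algebra is $b$-bounded over $A$.

We call a local ring *strictly complete* if it is complete and has an algebraically closed residue field. Every local ring has a flat local homomorphism to a strictly complete ring of the same dimension [11, $0_{\rm III}$, 10.3.1]. Complete local rings are excellent. In particular, they are catenary, their regular loci are open, and a complete local domain has finite integral closure in every finite extension of its quotient field.

Let $T$ be a Noetherian ring. An open set $U\subset\operatorname{Spec}T$ is *big* if it contains every prime $P$ such that $\operatorname{ht}(P/\mathfrak p)\le1$ for some minimal prime $\mathfrak p\subset P$. Suppose that $T$ is complete local. We write $T'=\prod T_i$ for the normalization of $T_{\rm red}$, where the $T_i$ are complete normal local domains, and $U'$ for the preimage of $U$ in $\operatorname{Spec}T'$. If $U$ is big, then $U'$ contains all primes of height at most one. Hence
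$$\mathcal O(U')=T'\qquad\text{and}\qquad Pic(U')\subset \prod Cl(T_i).\tag{1}$$

We shall often use the following fact.

**(N)** Let $\mathcal N$ be a nilpotent ideal sheaf on a scheme $Y$, defining a closed subscheme $Y_0$. The kernel of $Pic(Y)\to Pic(Y_0)$ is a quotient of $H^1(Y,1+\mathcal N)$, and equals it if the global units of $Y_0$ lift to $Y$. The sheaf $1+\mathcal N$ is uniquely $\ell$-divisible if $\ell$ is invertible on $Y$. It is killed by $p^e$ if $Y$ has characteristic $p$ and $\mathcal N^{p^e}=0$.

Here is the main result of this section.

**Theorem 1.1.** *Let $R$ be a Noetherian local domain. Then $Cl(R)$ is bounded over $R$.*

We prepare the proof with several lemmas.

**Lemma 1.2.** *Over a fixed ring, the following statements hold.*

*(1) A group is $b$-bounded if and only if all its finitely generated subgroups are.*

*(2) If $0\to G'\to G\to G''$ is exact, $G'$ is $b'$-bounded, and $G''$ is $b''$-bounded, then $G$ is $(b'+b'')$-bounded.*

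*(3) The quotient of a $b$-bounded group $G$ by a subgroup with $r$ generators is $(b+r)$-bounded.*

**Proof.** We have $r_\ell(\ell^eG)\le b$ if and only if $\ell^eH$ can be generated by $b$ elements for every finite $\ell$-subgroup $H$ of $G$. This gives (1).

For (2), let $H\subset G$ be a finite $\ell$-group and put $H'=H\cap G'$. Suppose that $\ell^{e'}H'$ has $b'$ generators and $\ell^{e''}(H/H')$ has $b''$ generators. Lift the latter to $H$, where they generate a subgroup $H_1$. Then $\ell^{e'+e''}H\subset H_1+\ell^{e'}H'$, and the right side has $b'+b''$ generators.

For (3), the preimage in $G$ of a finite $\ell$-subgroup $H$ of the quotient is finitely generated of rank at most $r$. So $H$ is a quotient of $H_1\oplus\mathbb Z^r$ for some finite $\ell$-subgroup $H_1$ of $G$. $\diamondsuit$

**Lemma 1.3.** *Let $R$ be a semilocal domain and $T$ a Noetherian faithfully flat $R$-algebra. For a nonzero ideal $J$ with $J^{-1}=R$, let $Cl_J(R)\subset Cl(R)$ be the group of classes of divisorial ideals that are invertible outside $V(J)$. Then $U=\operatorname{Spec}T\setminus V(JT)$ is big, and extension of ideals embeds $Cl_J(R)$ in $Pic(U)$. Every finitely generated subgroup of $Cl(R)$ lies in some $Cl_J(R)$.*

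**Proof.** The condition $J^{-1}=R$ means that $J$ has grade at least two, and then so does $JT$. For a minimal prime $\mathfrak p\subset P$ we have $\operatorname{depth}T_P\le\operatorname{ht}(P/\mathfrak p)$. Hence $U$ is big.

The map to $Pic(U)$ is a homomorphism, because the $v$-operation commutes with localization. If $I$ is divisorial, its module of sections outside $V(J)$ is $\bigcup_n(I:J^n)=I$. By flat base change, the module of sections of $I\otimes T$ over $U$ is $I\otimes T$. In particular $\mathcal O(U)=T$. So if $I$ becomes trivial on $U$, then $I\otimes T\cong T$. By faithful flatness $I$ is invertible, and hence principal.

Finally, the classes of $t$-invertible $t$-ideals $I_1,\dots,I_r$ lie in $Cl_J(R)$ for $J=\prod I_iI_i^{-1}$. $\diamondsuit$

**Lemma 1.4.** *Let $T$ be strictly complete, $U$ big, and $\ell$ invertible in $T$. Then the subgroup of $Pic(U)$ killed by $\ell$ is naturally isomorphic to $H^1_{et}(U,\mu_\ell)$.*

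**Proof.** The map $\mathcal O(U)\to\mathcal O(U')=T'$ has nilpotent kernel. Its image is finite over $T$, and so is a product of strictly complete rings. By Hensel's lemma, $\mathcal O(U)^*$ is $\ell$-divisible. Now apply the Kummer sequence. $\diamondsuit$

The next lemma controls $p$-primary torsion under normalization.

**Lemma 1.5.** *Let $T$ be a complete local ring of characteristic $p$, and let $d_0,d_1:B\to C$ be homomorphisms of reduced finite $T$-algebras. Define $\partial:B^*\to C^*$ by $\partial u=d_0(u)/d_1(u)$. There is an integer $N\ge1$ with the following property: if $c\in C^*$ and $c^q\in\partial B^*$ for some power $q$ of $p$, then $c^N\in\partial B^*$.*

**Proof.** By Noetherian induction, we assume the statement for all proper quotients of $T$. In particular, we may assume that $T$ is reduced. Fix a minimal prime $\mathfrak p$ and put $K=T_{\mathfrak p}$. The rings $B_K=B\otimes K$ and $C_K=C\otimes K$ are finite products of fields. The integral closure $\tilde B$ of $T$ in $B_K$ is finite over $T$.

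Choose $h\in T\setminus\mathfrak p$ that kills the kernel of $C\to C_K$ and the cokernel of $B\to\tilde B$. Unless $T$ is a field, take $h$ to be a nonunit. The map
$$C\longrightarrow C_K\times C/\sqrt{hC}\tag{2}$$
is injective, since an element of $\sqrt{hC}$ killed by $h$ is nilpotent.

Let $c$ and $q$ be as in the statement. Apply the induction hypothesis to the $T/hT$-algebras $B/\sqrt{hB}$ and $C/\sqrt{hC}$. Units of $B/\sqrt{hB}$ lift to the semilocal ring $B$. We thus obtain $N_1$, independent of $c$ and $q$, and $u_1\in B^*$ such that
$$c_1:=c^{N_1}/\partial u_1\equiv1\pmod{\sqrt{hC}}.$$
We still have $c_1^q=\partial u$ for some $u\in B^*$.

Let $L/K$ be a finite normal extension containing the conjugates of all factors of $B_K$ and $C_K$. Let $\Sigma_B$ and $\Sigma_C$ be the sets of $K$-homomorphisms of these rings to $L$. View elements of $B_K$ and $C_K$ as $\operatorname{Aut}(L/K)$-equivariant functions on these sets with values in $L$. There is a fixed power of $p$ that carries every equivariant function on $\Sigma_B$ into $B_K$. Indeed, the fixed field of the stabilizer of $\sigma\in\Sigma_B$ is finite and purely inseparable over $\sigma(B_K)$.

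The map $\partial$ is induced by an equivariant integer matrix $\Phi:\mathbb Z^{\Sigma_B}\to\mathbb Z^{\Sigma_C}$, acting multiplicatively on $L^*$-valued functions. By Maschke's theorem over $\mathbb Q$, there are an equivariant integer matrix $\Psi$ and an integer $m\ge1$ with $\Phi\Psi\Phi=m\Phi$. Put $w=\Psi(c_1)$. Then
$$\Phi(w)^q=\Phi\Psi\Phi(u)=c_1^{qm},\qquad\text{so}\qquad \Phi(w)=c_1^m.$$

Let $O$ be the integral closure of $T$ in $L$. The values of $c_1$, and hence those of $w$, are units of $O$ congruent to $1$ modulo $\sqrt{hO}$. Choose a power $q'$ of $p$, independent of $c$ and $q$, so large that $w^{q'}\in B_K$ and $(\sqrt{hO})^{q'}\subset h^2O$. Then $w^{q'}\in1+h^2\tilde B$. Thus $w^{q'}$ is the image of a unit $v\in1+hB$.

The elements $\partial v$ and $c_1^{mq'}$ have the same image under (2), so they are equal. We may take $N=N_1mq'$. $\diamondsuit$

**Lemma 1.6.** *Let $T$ be strictly complete. There is an integer $b$ such that the kernel of $Pic(U)\to Pic(U')$ is $b$-bounded over $T$ for every big $U$.*

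**Proof.** Put $T''=T'\otimes_TT'$, with its two maps $d_0,d_1:T'\to T''$. Let $U''$ be the preimage of $U$ in $\operatorname{Spec}T''$.

Let $\ell$ be invertible in $T$. For the finite maps $\pi':U'\to U$ and $\pi'':U''\to U$, the sequence of étale sheaves
$$1\to\mu_\ell\to\pi'_*\mu_\ell\to\pi''_*\mu_\ell$$
is exact, as one sees on geometric stalks. So the kernel of $H^1_{et}(U,\mu_\ell)\to H^1_{et}(U',\mu_\ell)$ is a subquotient of $H^0(U'',\mu_\ell)$. By Lemma 1.4, the $\ell$-rank in question is at most the number of minimal primes of $T''$.

Now let $T$ have characteristic $p$. It suffices to bound the exponent of the $p$-primary part of the kernel independently of $U$. Put
$$W=\{y\in T'\mid d_0(y)-d_1(y)\text{ is nilpotent}\}.$$
This is a finite $T_{\rm red}$-algebra, and its formation commutes with localization in $T$. We claim that
$$W^{p^e}\subset T_{\rm red}\quad\text{for some }e.\tag{3}$$
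Two homomorphisms from $W$ to an algebraically closed field extend to $T'$. So if they agree on $T$, they are equal. Thus over each prime of $T$ lies exactly one prime of $W$, with purely inseparable residue field extension.

Put $W_j=T_{\rm red}[W^{p^j}]$. The supports of the modules $W_j/T_{\rm red}$ stabilize. Suppose that $P$ is a minimal prime of the stable support. For large $j$, the ring $(W_j)_P$ is local, and a power of its maximal ideal lies in $(T_{\rm red})_P$. Each element of $(W_j)_P$ therefore has some $p^i$-th power in $(T_{\rm red})_P$. This removes $P$ from the support for larger $j$, a contradiction. So (3) holds.

Let $C$ be the product of the normalizations of the domains $T''/\mathfrak q$, where $\mathfrak q$ runs through the generic points of $U''$. As $U$ varies, only finitely many rings $C$ occur. Choose one $N$ for which Lemma 1.5 holds for all the resulting pairs of maps $T'\to C$.

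Let $L\in Pic(U)$ have a generator $s$ on $U'$, and let $L^q$ have a generator $\tau$ on $U$, where $q$ is a power of $p$. By (1), $s^q=u\tau$ with $u\in T'^*$. The unit $g=d_0^*s/d_1^*s$ on $U''$ satisfies $g^q=d_0(u)/d_1(u)$. By normality, its values at the generic points define $c\in C^*$ with $c^q=\partial u$. Hence $c^N=\partial v$ for some $v\in T'^*$.

The two pullbacks of the generator $v^{-1}s^N$ of $L^N|_{U'}$ now agree on $U''_{\rm red}$. So, with respect to a generator of $L^N$ on a principal open set $D(a)\subset U$, this section is given by a unit of $W_a$. By (3), its $p^e$-th power descends to a generator of $L^{Np^e}$ on $U_{\rm red}$. By (N), a further fixed $p$-power of this sheaf is trivial on $U$. $\diamondsuit$

We turn to normal rings. The argument in dimension two is classical.

**Lemma 1.7.** *If $T$ is a strictly complete normal domain of dimension at most two, then $Cl(T)$ is bounded over $T$.*

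**Proof.** We may assume that $T$ is singular of dimension two. Let $k$ be its residue field. By [22], there is a proper birational map $Y\to\operatorname{Spec}T$ with $Y$ regular. Its reduced closed fiber $E$ is a connected curve, with components $E_i$, and $Cl(T)=Pic(Y)/\langle E_i\rangle$. By Lemma 1.2(3), it suffices to show that $Pic(Y)$ is bounded.

The matrix $(E_i\cdot E_j)$ is negative definite [21, Lemma 14.1]. So there is an effective divisor $Z$ with support $E$ such that $Z\cdot E_i<0$ for all $i$. Then $\mathcal O_Z(-Z)$ is ample, and $H^1(Z,\mathcal O_Z(-nZ))=0$ for all $n\ge n_0$, for some $n_0\ge1$. Consequently $Pic((n+1)Z)\to Pic(nZ)$ is injective for $n\ge n_0$.

Suppose that $L\in Pic(Y)$ is trivial on $n_0Z$. Then it is trivial on every $nZ$. The images of $H^0(nZ,L)$ in the finite length module $H^0(Z,L)$ stabilize, and each contains a generator of $L|_Z$. By the theorem on formal functions, some such generator lifts to $Y$. By properness, the lift vanishes nowhere. Thus $Pic(Y)$ embeds in $Pic(n_0Z)$.

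The units $k^*$ of $E$ lift to $T$. By (N), the kernel of $Pic(n_0Z)\to Pic(E)$ is bounded over $T$. Finally, $Pic(E)/Pic^0(E)$ is torsion-free, and $Pic^0(E)$ is obtained by extensions from the $k$-points of an abelian variety, a torus, and a unipotent group [2, Section 9.2]. All of these are bounded over $k$. Apply Lemma 1.2(2). $\diamondsuit$

The following lemma lowers the dimension. Its essential feature is that one hypersurface serves for all classes.

**Lemma 1.8.** *Let $T$ be a strictly complete normal domain of dimension at least three. Let $G_0\subset Cl(T)$ consist of the classes that vanish in $Cl(T_P)$ for every prime $P$ of height two. There is a nonzero nonunit $f\in T$ with the following property. For each finitely generated subgroup $H\subset G_0$, there are a big open set $V_1\subset\operatorname{Spec}(T/fT)$ and a homomorphism $H\to Pic(V_1)$ whose kernel is $1$-bounded over $T$.*

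**Proof.** By Cohen's theorem, $T$ is finite over a regular local subring $A$. If $T$ has characteristic zero, let $f$ be any nonzero nonunit of $A$.

Suppose that $T$ has characteristic $p$, and let $K$ be its quotient field. The ring $T^{1/p}$ is finite over $T$. Choose a $K$-linear retraction $\rho:K^{1/p}\to K$, a finite free $A$-module $F$, and nonzero nonunits $c,c'\in A$ such that
$$c\rho(T^{1/p})\subset T,\qquad c'T^{1/p}\subset F\subset T^{1/p}.$$
Put $f=cc'$. We claim that:

$(*)$ If $M$ is a divisorial ideal with $(M^p)_v=aT$, then multiplication by $f$ on $M$ factors $A$-linearly through $F$.

Indeed, $m\mapsto a^{-1/p}m$ maps $M$ into $T^{1/p}$. For $y\in T^{1/p}$ put $\beta(y)=c\rho(a^{1/p}y)$. If $z\in M^{-1}$, then $za^{1/p}\in T^{1/p}$, so $z\beta(y)\in T$. Hence $\beta(y)\in M_v=M$. Since $\beta(a^{-1/p}m)=cm$, multiplication by $c$ on $M$ factors through $T^{1/p}$. This proves $(*)$.

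We return to arbitrary characteristic. Ideals representing generators of $H$ are invertible outside a closed set of codimension at least three. Its image $Z$ in $\operatorname{Spec}A$ also has codimension at least three. Let $V\subset\operatorname{Spec}T$ be the preimage of the complement of $Z$, and put $V_n=V\cap\operatorname{Spec}(T/f^nT)$. Then $H\subset Pic(V)\subset Cl(T)$. Since $V$ contains all primes of height at most two, each $V_n$ is big. We show that the kernel of $Pic(V)\to Pic(V_1)$ is $1$-bounded.

Let $L\in Pic(V)$ be represented by a divisorial ideal $M$. Then $H^1(V,L)=H^2_Z(M)$. The $A$-module $M$ is reflexive, so it is the kernel of a map $F_1\to F_0$ of finite free $A$-modules. As $H^i_Z(A)=0$ for $i\le2$, we obtain
$$H^1(V,L)\cong H^0_Z(\operatorname{coker}(F_1\to F_0)).$$
This module is finitely generated, so some $f^j$ kills its $f$-power torsion.

*For any such $j$, if $L$ is trivial on $V_{j+1}$, then $L$ is trivial.* To see this, take a generator on $V_{j+1}$. The obstruction to lifting it to $V$ is an element $\omega\in H^1(V,L)$ killed by $f^{j+1}$. The obstruction to lifting its restriction to $V_1$ is $f^j\omega=0$. Hence $L$ has a section $s$ that vanishes nowhere on $V_1$. If $s$ vanished at a prime $P$ of height one, it would vanish at a minimal prime of $P+fT$. Such a prime has height at most two and lies in $V_1$, which is impossible. So $s$ generates $L$.

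Now suppose that $L$ is trivial on $V_1$. If $L^\ell$ is trivial and $\ell$ is invertible, then $L$ is trivial on every $V_n$, by Lemma 1.4 and the invariance of étale cohomology under nilpotent thickenings. So $L$ is trivial.

Finally, suppose that $T$ has characteristic $p$ and that $L$ has order $p^2$. By (N), $L^p$ is trivial on $V_2$. By $(*)$ and the vanishing of $H^2_Z(F)$, the element $f$ kills $H^1(V,L^p)$. Taking $j=1$ shows that $L^p$ is trivial, a contradiction. So the kernel has no element of order $p^2$. $\diamondsuit$

**Proof of Theorem 1.1.** We prove the following statement by induction on $d$.

$(\mathrm B_d)$ If $T$ is strictly complete of dimension at most $d$, there is an integer $b$ such that $Pic(U)$ is $b$-bounded over $T$ for every big $U$.

By Lemmas 1.3 and 1.2(1), $(\mathrm B_d)$ implies the theorem in dimension at most $d$. By (1) and Lemma 1.6, to prove $(\mathrm B_d)$ it suffices to show that $Cl(T)$ is bounded for every strictly complete normal domain $T$ of dimension at most $d$. For $d\le2$ this is Lemma 1.7.

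Let $T$ be normal of dimension $d\ge3$. Its singular locus is closed of codimension at least two, so it contains only finitely many primes $P_1,\dots,P_s$ of height two. With $G_0$ and $f$ as in Lemma 1.8, the sequence
$$0\to G_0\to Cl(T)\to\prod_{i=1}^sCl(T_{P_i})$$
is exact. The last term is bounded by the theorem in dimension two. The group $G_0$ is bounded by Lemma 1.8, Lemma 1.2, and $(\mathrm B_{d-1})$ applied to $T/fT$. Hence $Cl(T)$ is bounded. $\diamondsuit$

**Corollary 1.9.** *If $R$ is a Noetherian semilocal domain, then $Cl(R)$ is bounded over $R$. In particular, the subgroup of $Cl(R)$ killed by an integer invertible in $R$ is finite. If $\mathbb Q\subset R$, the torsion subgroup of $Cl(R)$ embeds in $(\mathbb Q/\mathbb Z)^b$ for some $b$.*

**Proof.** Locally principal ideals of $R$ are principal. So $Cl(R)$ embeds in the finite product of the groups $Cl(R_{\mathfrak m})$. $\diamondsuit$

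## 2. A realization theorem and the classification

In the first part of this section, $T$ is a complete semilocal ring with Jacobson radical $\mathfrak m$ and total quotient ring $Q$, and $U=\operatorname{Spec}T\setminus V(\mathfrak m)$.

**Theorem 2.1.** *Assume that $T$ has depth at least two at each maximal ideal, that $Q$ contains a field, and that the residue fields at the maximal ideals all have the same uncountable cardinality $\kappa$. Let $G$ be a subgroup of $Pic(U)$ with $|G|<\kappa$. Then $T$ is the completion of a Noetherian semilocal normal domain $R$ such that extension of ideals gives an isomorphism $Cl(R)\cong G$.*

We keep these hypotheses until the theorem is proved. A *divisor* will mean a Cartier divisor on $U$. Put
$$X=\{P\mid\operatorname{depth}T_P\le1\}\subset U,$$
and write $k(P)$ for the residue field of $T_P$. We have $\mathcal O(U)=T$. For an effective divisor $D$, let $I(D)=\Gamma(U,\mathcal O(-D))$. This is an ideal of $T$.

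The points of $X$ on an effective divisor $D$ are exactly the associated points of $D$. They are finite in number, and there is at least one if $D\ne0$. It follows that effectivity of a divisor, and membership of an element of $Q$ in $T$ or in $I(D)$, can be tested at the points of $X$. Two effective divisors are *coprime* if they have no common point in $X$.

An *admissible pair* $(F,\mathcal S)$ consists of a subfield $F\subset Q$ and a set $\mathcal S$ of pairwise coprime nonzero effective divisors with classes in $G$, such that each $f\in F^*$ satisfies
$$\operatorname{div}f=\sum_{D\in\mathcal S}v_D(f)\,D$$
for some integers $v_D(f)$, almost all zero. Its *size* is $\max(\aleph_0,|F|,|\mathcal S|)$, and the pair is *small* if its size is less than $\kappa$. An *extension* is an admissible pair $(F',\mathcal S')$ with $F\subset F'$ and $\mathcal S\subset\mathcal S'$. The union of a chain of admissible pairs is admissible.

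For $P\in X$, let $V_P$ be the ring of elements of $F$ whose image in the total quotient ring of $T_P$ lies in $T_P$. If $P$ lies on $D\in\mathcal S$, then $V_P$ is given by the condition $v_D\ge0$. Otherwise $V_P=F$. So $V_P$ is a valuation ring of $F$, and $V_P\to T_P$ is a local homomorphism. Let $F_P\subset k(P)$ be the residue field of $V_P$. The domain
$$F\cap T=\bigcap_{P\in X}V_P\tag{4}$$
is integrally closed.

Let $Y\subset X$ consist of the associated primes of $T$ and the points of $X$ on members of $\mathcal S$. Its cardinality is at most the size of the pair.

**Lemma 2.2.** *Let $M$ be a finite $T$-module. Consider fewer than $\kappa$ triples $(P,\lambda,c)$, where $P$ is prime, $\lambda:M\to k(P)$ is a nonzero linear map, and $c\in k(P)$. Then some $m\in M$ satisfies $\lambda(m)\ne c$ for all these triples.*

**Proof.** Let $m_1,\dots,m_r$ generate $M$. Choose a subset $\Theta\subset T$ of cardinality $\kappa$ whose pairwise differences are units. For each triple, the equation $\sum_{i=1}^r\theta^i\lambda(m_i)=c$ has at most $r$ solutions $\theta\in\Theta$. Take $m=\sum\theta^im_i$ for a $\theta$ that solves none of these equations. $\diamondsuit$

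Call $x\in T$ *generic* for $(F,\mathcal S)$ if the following two conditions hold.

(a) For each associated prime $P$ of $T$, the residue of $x$ in $k(P)$ is transcendental over $F_P$.

(b) For each $D\in\mathcal S$ there are $\alpha\in F^*$ and $\beta\in F$ such that, for every $P\in X$ on $D$, the element $(x-\beta)/\alpha$ lies in $T_P$ and has residue transcendental over $F_P$.

**Lemma 2.3.** *Let $x$ be generic. Then $x$ is transcendental over $F$ and generates a subfield $F(x)$ of $Q$. For each monic irreducible $\pi\in F[t]$ we can write*
$$\operatorname{div}\pi(x)=E_\pi+\sum_{D\in\mathcal S}n_DD,$$
*where $E_\pi$ is effective and coprime to the members of $\mathcal S$. Adjoining the nonzero $E_\pi$ to $\mathcal S$ gives an extension of the same size with field $F(x)$.*

**Proof.** By (a), the value at $x$ of a nonzero polynomial over $F$ is a unit at every associated prime of $T$. Hence it is a unit of $Q$. This proves the first assertion.

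Let $D\in\mathcal S$, with $\alpha,\beta$ as in (b). Write $\pi(\beta+\alpha t)=\gamma\pi_0(t)$, where $\gamma\in F^*$ and the minimum of $v_D$ on the nonzero coefficients of $\pi_0$ is zero. By (b), $\pi_0((x-\beta)/\alpha)$ is a unit at every $P\in X$ on $D$. Put $n_D=v_D(\gamma)$. Then $\operatorname{div}\pi(x)$ agrees with $n_DD$ at all these points. Only finitely many $n_D$ are nonzero, because $\pi(x)$ is a unit at all but finitely many points of $X$.

The divisor $E_\pi=\operatorname{div}\pi(x)-\sum n_DD$ has class in $G$ and is trivial at the points of $Y$. At $P\in X\setminus Y$, the ring $F[x]$ maps into $T_P$, and $\pi(x)$ is a local equation for $E_\pi$. So $E_\pi$ is effective. For $\pi\ne\pi'$, a relation $a\pi+a'\pi'=1$ in $F[t]$ shows that no such $P$ lies on both $E_\pi$ and $E_{\pi'}$. Finally, $F^*$ and the elements $\pi(x)$ generate $F(x)^*$. $\diamondsuit$

**Lemma 2.4.** *Let $(F,\mathcal S)$ be small, let $y\in T$, and let $J$ be an ideal of $T$ containing a regular element. Assume that for each $D\in\mathcal S$ there are $\alpha\in F^*$ and $\beta\in F$ such that*
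$$J_P=\alpha T_P\quad\text{and}\quad y-\beta\in J_P\qquad\text{for all }P\in X\text{ on }D.$$
*Then the field of some extension of the same size meets $y+J$.*

**Proof.** At the associated primes of $T$ put $\alpha=1$ and $\beta=0$. For $P\in Y$, let $\lambda_P:J\to k(P)$ send $j$ to the residue of $j/\alpha$. This linear map is nonzero. The element $y+j$ is generic provided that each $\lambda_P(j)$ avoids a certain translate of the algebraic closure of $F_P$ in $k(P)$. The number of conditions is at most the size of the pair. Apply Lemmas 2.2 and 2.3. $\diamondsuit$

An admissible pair is *closed* if $IT\cap F=I$ for every finitely generated ideal $I$ of $F\cap T$. The union of a chain of closed pairs is closed.

**Lemma 2.5.** *Every small pair has a closed extension of the same size.*

**Proof.** Let $c,a_1,\dots,a_n\in F\cap T$, with the $a_i$ nonzero, and suppose that $c=\sum a_iy_i$ with $y_i\in T$. We show by induction on $n$ that this equation has a solution in $F'\cap T$ for some extension of the same size. If $n=1$, then $y_1=c/a_1\in F$.

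Let $n\ge2$, and put $J=((a_2,\dots,a_n)T:_Ta_1)$. For $D\in\mathcal S$, choose $i\ge2$ with $v_D(a_i)$ minimal, and let $P\in X$ lie on $D$. There are two cases.

- If $v_D(a_1)\ge v_D(a_i)$, then $J_P=T_P$. Take $\alpha=1$ and $\beta=0$.
- Otherwise $J_P=(a_i/a_1)T_P$ and $y_1-c/a_1\in J_P$. Take $\alpha=a_i/a_1$ and $\beta=c/a_1$.

By Lemma 2.4, an extension of the same size contains some $x\in y_1+J$. Then $c-a_1x\in(a_2,\dots,a_n)T$, and the induction hypothesis applies.

The number of such equations is at most the size of the pair. Well-order them and treat them successively, taking unions at limit steps. Repeating this whole process countably many times gives the required extension. $\diamondsuit$

**Lemma 2.6.** *Let $(F,\mathcal S)$ be small and $0\ne g\in G$. There are an effective divisor $D$ of class $g$ and an extension $(F',\mathcal S')$ of the same size such that $I(D)$ is generated by elements of $F'\cap T$.*

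**Proof.** Since $U$ is quasi-affine, an invertible sheaf of class $g$ is generated by finitely many global sections. By Lemma 2.2, it has a section that vanishes at no point of $Y$. This section defines a nonzero effective divisor $D$ of class $g$, coprime to the members of $\mathcal S$. Put $J=I(D)$.

We have $J_P=T_P$ for $P\in Y$. By Lemma 2.2, there is $x\in J$ whose residue is transcendental over $F_P$ for every $P\in Y$, and which generates $J_P$ for every $P\in X$ on $D$. Then $x$ is generic. In the notation of Lemma 2.3,
$$E_t=\operatorname{div}x=D+D',$$
where $D'$ is effective, coprime to $D$, and of class $-g$. In the extension given by that lemma, replace $E_t$ by the two divisors $D$ and $D'$. We still have an extension of $(F,\mathcal S)$.

Let $y_1,\dots,y_r$ generate $J$. In this pair and in all its small extensions, Lemma 2.4 applies to $y_i$ and $\mathfrak mJ$. Indeed, take $\beta=0$, with $\alpha=x$ for $D$ and $\alpha=1$ for the other divisors. After $r$ applications, the field meets every coset $y_i+\mathfrak mJ$. Nakayama's lemma finishes the proof. $\diamondsuit$

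**Proof of Theorem 2.1.** Start with the prime field of $Q$ and the divisors $\operatorname{div}p$, where $p$ runs through the primes that are neither zero nor invertible in $T$. This is an admissible pair. Apply Lemma 2.6 successively to all nonzero $g\in G$, taking unions at limit steps. The resulting pair has size at most $\mu=\max(\aleph_0,|G|)<\kappa$.

Index the elements of $T/\mathfrak m^2$ by the ordinals $\xi<\kappa$. At stage $\xi$, take the union of the pairs already constructed. Extend it so that its field meets the $\xi$-th coset, using Lemma 2.4 with $J=\mathfrak m^2$, $\alpha=1$, and $\beta=0$. Then apply Lemma 2.5. The pair at stage $\xi$ has size at most $\max(\mu,|\xi|)<\kappa$, so the construction can continue. Let $(F,\mathcal S)$ be the union of all stages, and put $R=F\cap T$.

The map $R\to T/\mathfrak m^2$ is onto, and $IT\cap R=I$ for all finitely generated ideals $I$. We now argue as in [18, Proposition 1]. Any ideal $I$ of $R$ contains a finitely generated ideal $I_0$ with $I_0T=IT$, and then $I=I_0$. So $R$ is Noetherian.

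Put $\mathfrak n=\mathfrak m\cap R$. By Nakayama's lemma, $\mathfrak nT=\mathfrak m$. It follows that $T=R+\mathfrak m^j$ and $R/\mathfrak n^j\cong T/\mathfrak m^j$ for all $j$. The elements of $1+\mathfrak n$ are units of $R$, since $F$ is a field. Thus $R$ is semilocal with completion $T$. It is normal by (4).

Let $I$ be an integral divisorial ideal of $R$. Write $I=f_0R\cap\dots\cap f_rR$, with $f_i\ne0$ in the quotient field and $f_0=1$. By flatness, and by testing membership at the points of $X$, we get
$$IT=\bigcap_if_iT=I(E),\qquad E=\sum_{D\in\mathcal S}\bigl(\max_iv_D(f_i)\bigr)D.$$
So $IT$ is invertible on $U$, with class in $G$. By faithful flatness, $I$ is invertible outside $V(\mathfrak n)$. Lemma 1.3, with $J=\mathfrak n$, now gives an embedding $Cl(R)\to G$.

For $0\ne g\in G$, we have arranged that $I(D)=IT$ for an ideal $I$ of $R$ and a divisor $D$ of class $g$. This ideal $I$ is invertible outside $V(\mathfrak n)$, and the class of $I_v$ maps to $-g$. So the embedding is onto. $\diamondsuit$

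It remains to find complete rings for which $Pic(U)$ is large. We use cones over curves, together with surfaces glued along a curve. For related computations on non-normal surfaces, see [16] and [20].

**Lemma 2.7.** *Let $b\ge1$, let $\kappa$ be an uncountable cardinal, and put $\Delta=\mathbb Q^{(\kappa)}\oplus(\mathbb Q/\mathbb Z)^b$. For each case below there is a two-dimensional complete Cohen–Macaulay local ring $T$, with residue field of cardinality $\kappa$ and punctured spectrum $U$, that has the stated properties.*

*(1) $T\supset\mathbb Q$, and $Pic(U)\supset\Delta$.*

*(2) $T$ has characteristic $p$, and $Pic(U)\supset\Delta\oplus(\mathbb Z/p^b\mathbb Z)^{(\kappa)}$.*

*(3) $T$ is flat over $\mathbb Z$ with residue characteristic $p$, and $Pic(U)\supset\Delta\oplus\mathbb Z(p^\infty)^{(\kappa)}$.*

**Proof.** Let $A$ be a two-dimensional complete normal local domain and $h\in A$ a nonzero nonunit. Put $B=A/hA$ and
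$$T=A[z]/(z^2-hz)\cong A\times_BA.$$
This ring is local and free over $A$. Let $U_A$ be the punctured spectrum of $A$, and let $Q(B)$ be the total quotient ring of $B$. The Mayer–Vietoris sequence of units gives an exact sequence
$$A^*\times A^*\to Q(B)^*\to Pic(U)\to Pic(U_A)\times Pic(U_A).$$
Pullback along $A\to T$, followed by the last map, is the diagonal of $Pic(U_A)=Cl(A)$. Therefore
$$Pic(U)\supset Cl(A)\oplus Q(B)^*/B^*.\tag{5}$$
In each case, let $k$ be an algebraically closed field of cardinality $\kappa$ and of the required residue characteristic.

(1) Take a smooth projective curve $C$ over $k$ of genus at least $b$, with a projectively normal embedding. Let $A$ be the completed local ring at the vertex of its cone. Then
$$Cl(A)\supset Pic(C)/\langle\mathcal O(1)\rangle\supset Pic^0(C)$$
by [15, Exercise II.6.3] and faithful flatness. The group $Pic^0(C)$ is divisible, has cardinality $\kappa$, and has countable torsion containing $(\mathbb Q/\mathbb Z)^b$. So it contains $\Delta$, and any $h$ will do.

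(2) Construct $A$ in the same way from a curve whose Jacobian has $p$-rank at least $b$. For example, the curve $w^p-w=\sum_{i=0}^b(u-c_i)^{-1}$, with distinct $c_i\in k$, has $p$-rank $b(p-1)$ by the Deuring–Shafarevich formula. Again $Cl(A)\supset\Delta$.

Let $x,y$ be a system of parameters of $A$, and put $q=p^{b-1}$ and $h=y^{q+1}$. For $c\in k$, the unit $1+cy/x$ of $Q(B)$ is killed by $p^b$. The map
$$c\longmapsto(1+cy/x)^q=1+c^qy^q/x^q$$
is a homomorphism from the additive group of $k$ to $Q(B)^*/B^*$. It is injective, because $x,y$ is a regular sequence and so $y^q\notin(x^q,y^{q+1})$. Letting $c$ run through an $\mathbb F_p$-basis of $k$, the units $1+cy/x$ therefore generate a copy of $(\mathbb Z/p^b\mathbb Z)^{(\kappa)}$ in $Q(B)^*/B^*$. Apply (5).

(3) Let $W$ be the ring of Witt vectors of $k$, with quotient field $K$. Take
$$A=W[[y]],\qquad h=y^2\prod_{i=1}^b(y-p^i).$$
Then $B=W[y]/(h)$ and $Q(B)=B[1/p]=K[y]/(y^2)\times K^b$. Writing $[c]$ for the Teichmüller lift of $c$, consider the subgroup
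$$H=\{(1+ay,[c_1],\dots,[c_b])\mid a\in K,\ c_i\in k^*\}\cong K\oplus(k^*)^b.$$
If an element of $H$ lies in $B$, then all $c_i=1$, because $\varphi(p^i)\equiv\varphi(0)\pmod p$ for $\varphi\in W[y]$. Thus $H\cap B^*$ corresponds to
$$N=\{a\in K\mid(ay,0,\dots,0)\in B\},$$
which is a nonzero ideal of $W$. So $Q(B)^*/B^*$ contains $K/N\oplus(k^*)^b$. Now $K/N\cong\mathbb Z(p^\infty)^{(\kappa)}$ and $k^*\cong\mathbb Q^{(\kappa)}\oplus\bigoplus_{\ell\ne p}\mathbb Z(\ell^\infty)$. Apply (5). $\diamondsuit$

We can now answer the first question of the introduction.

**Theorem 2.8.** *Let $G$ be an abelian group.*

*(1) $G$ is the class group of a Noetherian local domain containing $\mathbb Q$ if and only if $\sup_\ell r_\ell(G)<\infty$.*

*(2) $G$ is the class group of a Noetherian local domain of characteristic $p$ if and only if $\sup_\ell r_\ell(p^eG)<\infty$ for some $e\ge0$.*

*(3) $G$ is the class group of a Noetherian local domain of mixed characteristic $(0,p)$ if and only if $\sup_{\ell\ne p}r_\ell(G)<\infty$.*

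*In each case the domain can be chosen normal, of any prescribed dimension $d\ge2$.*

**Proof.** Necessity is Theorem 1.1. For sufficiency, choose $\kappa>\max(\aleph_0,|G|)$ and take $b$ sufficiently large. An abelian group has the same $\ell$-ranks as its divisible hull. So in cases (1) and (3), $G$ embeds in the corresponding group of Lemma 2.7.

In case (2), embed $p^bG$ in $\Delta$. Since $\Delta$ is divisible, this embedding extends to a homomorphism $G\to\Delta$. The resulting map $G\to\Delta\oplus G/p^bG$ is injective, and $G/p^bG$ embeds in $(\mathbb Z/p^b\mathbb Z)^{(\kappa)}$.

In all three cases, Theorem 2.1 gives a two-dimensional normal local domain $(R,\mathfrak n)$ with $Cl(R)\cong G$. For larger $d$, let $R'$ be the localization of $R[X_1,\dots,X_{d-2}]$ at $(\mathfrak n,X_1,\dots,X_{d-2})$. The map $Cl(R)\to Cl(R')$ is onto by the theorems of Gauss and Nagata [9, Sections 7 and 8]. It is injective by faithful flatness. $\diamondsuit$

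**Theorem 2.9.** *Let $G$ be an abelian group, and let $n\ge1$ and $d\ge2$. The following statements are equivalent.*

*(i) $G$ is the class group of a Noetherian domain with at most $n$ maximal ideals.*

*(ii) $G$ is the class group of a $d$-dimensional Noetherian normal domain with exactly $n$ maximal ideals.*

*(iii) There is a set $\Pi$ of at most $n$ primes such that $\sup_{\ell\notin\Pi}r_\ell(G)<\infty$.*

**Proof.** (ii)$\Rightarrow$(i) is clear.

(i)$\Rightarrow$(iii) At most $n$ primes are noninvertible in the domain. Apply Corollary 1.9.

(iii)$\Rightarrow$(ii) Choose primes $p_1,\dots,p_n$, not necessarily distinct, that include those of $\Pi$. Let $T_i$ be the ring of Lemma 2.7(3) for $p_i$, with the same large $b$ and $\kappa$ for all $i$. Put $T=\prod T_i$. Then $Pic(U)$ contains the divisible hull of $G$. Theorem 2.1 gives the required ring in dimension two. For larger $d$, adjoin indeterminates as above and semilocalize at the $n$ corresponding maximal ideals. $\diamondsuit$

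**Example 2.10.** Every torsion-free abelian group and every abelian $p$-group is the class group of a two-dimensional Noetherian normal local domain. In particular, $(\mathbb Z/2\mathbb Z)^{(\aleph_0)}$ and $(\mathbb Z/3\mathbb Z)^{(\aleph_0)}$ occur. Their direct sum $(\mathbb Z/6\mathbb Z)^{(\aleph_0)}$ is not the class group of any Noetherian local domain, although it occurs with two maximal ideals. So Chouinard's quasi-local Krull domains cannot in general be chosen Noetherian. $\diamondsuit$

**Example 2.11.** The group $\bigoplus_{j\ge1}\mathbb Z/p^j\mathbb Z$ is the class group of a Noetherian local domain, and every such domain has mixed characteristic $(0,p)$. The group $\bigoplus_\ell(\mathbb Z/\ell\mathbb Z)^\ell$ has all its ranks finite, yet it is not the class group of any Noetherian semilocal domain. $\diamondsuit$

**Remark 2.12.** The normal domains obtained from Lemma 2.7 have reducible completions, so they are not excellent. We make no claim about which groups are realized by excellent normal local domains. In particular, the question of [5] for local rings of complex varieties is not settled here.

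## 3. Application: class groups of graded domains

Let $R=R_0\oplus R_1\oplus\cdots$ be a graded domain with quotient field $K$, and let $S$ be its set of nonzero homogeneous elements. The ring $R_S$ is a field or a Laurent polynomial ring in one variable over a field. So it is a principal ideal domain, and its units are homogeneous. When $R_0$ is local, $\mathfrak M$ denotes the unique maximal homogeneous ideal of $R$.

**Theorem 3.1.** *If $R$ is Noetherian and $R_0$ is local, then $Cl(R)$ is bounded over $R$. In each of the three cases for the characteristic of $R_0$, the groups that occur as $Cl(R)$ for such rings are exactly those listed in Theorem 2.8. The same is true for $HCl(R)$.*

For almost normal $R$, one can reduce to $HCl(R)$ by [8, Corollary 1.8]. In general $Cl(R)\ne HCl(R)$, and we must compare the torsion of the two groups.

**Lemma 3.2.** *Let $B_0$ be a local domain of characteristic $p$, with quotient field $L$. There is an integer $e$ with the following property. If $B\subset L$ is a localization of $B_0$, $w\in L$, and $w^q\in B$ for some power $q$ of $p$, then $w^{p^e}\in B$.*

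**Proof.** After multiplying $w$ by a denominator of $w^q$, we may assume that $B=B_0$. Let $T$ be the completion of $B_0$. The elements of the total quotient ring of $T_{\rm red}$ that have some $p^i$-th power in $T_{\rm red}$ form a subalgebra of $T'$. This subalgebra is finite over $T$, so one exponent $p^{e_1}$ serves for all its elements.

Hence, in $L\otimes_{B_0}T$, the element $w^{p^{e_1}}$ is the sum of an element of $T$ and a nilpotent. A further fixed $p$-power lies in $T\cap L=B_0$. $\diamondsuit$

The first part of the next result needs no finiteness or normality hypothesis. A counterpart in $K$-theory follows from the module structures of Weibel [25].

**Proposition 3.3.** *(1) Every element of $Cl(R)$ whose order is finite and invertible in $R$ lies in $HCl(R)$.*

*(2) Suppose that $R$ is Noetherian of characteristic $p$ and that $R_0$ is local. Then some power of $p$ multiplies the $p$-primary subgroup of $Cl(R)$ into $HCl(R)$.*

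**Proof.** Let $I$ be a $t$-invertible $t$-ideal whose class has order $n$. Multiplying $I$ by an element of $K^*$, we may assume that $IR_S=R_S$. Since $I$ is $v$-finite, $sI\subset R$ for some $s\in S$. Then $(I^n)_t=aR$, where $a$ is a unit of $R_S$. So $a$ is homogeneous, say of degree $m$.

Put $t=1+z$, with $z$ an indeterminate. For $y=\sum y_j\in R_S$, with $y_j$ of degree $j$, define $\delta(y)=\sum y_jt^j$. As $\delta(y)\equiv y\pmod z$, this homomorphism extends to $K\to K[[z]]$. It maps $R_P$ into $R[t]_{(P,z)}\subset R_P[[z]]$ for every prime $P$.

Let $P$ be a maximal $t$-ideal. Write $IR_P=fR_P$, so that $f^n=ua$ for a unit $u$ of $R_P$. The series $w=\delta(f)/f$ has constant term $1$, and
$$w^n=t^m\delta(u)/u\in R[t]_{(P,z)}.\tag{6}$$

(1) Since $n$ is invertible, the right side of (6) has an $n$-th root in $1+zR_P[[z]]$. Such a root is unique in $1+zK[[z]]$, so $w\in R_P[[z]]$. For $y\in I$ we obtain
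$$\sum_j(y_j/f)\,t^j=w\,\delta(y/f)\in R_P[[z]].$$
Multiplying by a power of $t$ turns the left side into an element of $K[z]\cap R_P[[z]]=R_P[t]$. Hence $y_j\in IR_P$ for all $j$. As $I=\bigcap_PIR_P$, the ideal $I$ is homogeneous.

(2) Let $n$ be a power of $p$. Take $e$ from Lemma 3.2 for $B_0=R[t]_{(\mathfrak M,z)}$, and put $I'=(I^{p^e})_t$. Let $y\in I'$. It suffices to show that $y_j\in I'R_P$ for every $j$ and every maximal $t$-ideal $P$.

If $P\cap S=\emptyset$, then $y_j\in R_S\subset R_P=I'R_P$. Otherwise $P$ is associated to a homogeneous principal ideal. So it is homogeneous and lies in $\mathfrak M$. By (6) and Lemma 3.2, $w^{p^e}\in R_P[[z]]$. The computation in (1), with $f^{p^e}$ in place of $f$, now gives $y_j\in I'R_P$. $\diamondsuit$

**Proof of Theorem 3.1.** By the graded Nakayama lemma, a homogeneous ideal that is principal at $\mathfrak M$ is principal. So $HCl(R)$ embeds in $Cl(R_{\mathfrak M})$, and it is $b$-bounded over $R$ for some $b$, by Theorem 1.1.

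By Proposition 3.3, $r_\ell(Cl(R))\le b$ for every invertible $\ell$. In characteristic $p$, the same proposition gives $r_p(p^{e+b}Cl(R))\le b$. Hence $Cl(R)$ is bounded.

Conversely, let $A$ be a normal local domain given by Theorem 2.8, and take $R=A[X]$. Then $Cl(R)=HCl(R)=Cl(A)$. $\diamondsuit$

**Example 3.4.** Let $k$ be a field of characteristic $p$ and $R=k[X^2,X^3]$. Then $HCl(R)=0$, while $Cl(R)$ is the additive group of $k$ [8, Example 2.18]. So the invertibility of the order cannot be omitted from Proposition 3.3(1). $\diamondsuit$
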